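\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title{Floer homotopy types and closed characteristics\\ of reversible hypersurfaces in cotangent bundles}
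\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension at least two with finite fundamental group. We prove that every smooth, fiberwise star-shaped hypersurface in $T^*M$ which is invariant under $\xi\mapsto-\xi$ carries infinitely many closed characteristics. There is no convexity, nondegeneracy or index hypothesis. For the unit cosphere bundle of a Riemannian metric this is the recent solution of the closed geodesic problem for such manifolds. Without convexity there is no energy functional on the free loop space. In its place we use a finite dimensional, filtered model of the Floer homotopy type of $T^*M$, which carries an action of a dihedral group. A duality argument for sheaves shows that, when $M$ has singly generated cohomology, the action filtration stays within a bounded distance of the filtration by degree. Smith theory then shows that, over arbitrarily long ranges of the action, different periodic orbits contribute independently of one another. This is incompatible with the action of time reversal on the cohomology of the loop space.
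\end{abstract}

\tableofcontents

\section*{Introduction}

Viterbo's theorem \cite{viterbo} computes the Floer homology of the cotangent bundle of a closed manifold $M$ in terms of the free loop space $LM$. Cohen \cite{cohen} showed, assuming a gluing theorem, how to assemble the periodic orbits into a spectrum, and compared it with the suspension spectrum of $LM$. Kragh \cite{kragh} constructed such spectra by finite dimensional approximation. When a group acts on a homotopy type there are fixed point sets, and these are not recorded by the homology groups. Our aim is to use this extra structure to find periodic orbits which the ranks of Floer homology do not detect.

A smooth hypersurface $\Sigma\subset T^*M$ is \emph{fiberwise star-shaped} if $\Sigma=H^{-1}(1)$ for a positive function $H$ which is smooth and homogeneous of degree one on the complement of the zero section. The Hamiltonian flow $\phi_t$ of $H$ restricts to the Reeb flow on $\Sigma$, and every Reeb flow for the standard contact structure on the cosphere bundle arises in this way. Its simple closed orbits are the \emph{closed characteristics} of $\Sigma$. We call $\Sigma$ \emph{reversible} if $H(x,-\xi)=H(x,\xi)$. Our main result is the following.

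\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of dimension $n\ge2$ with finite fundamental group. Then every reversible, fiberwise star-shaped hypersurface in $T^*M$ carries infinitely many closed characteristics.
\end{theorem}

Reversibility cannot be dropped, by Katok's examples \cite{katok}. Hofer and Viterbo \cite{hv} proved that one closed characteristic always exists. McLean \cite{mclean} and Hryniewicz and Macarini \cite{hm}, extending Gromoll and Meyer \cite{gm}, found infinitely many when the Betti numbers of $LM$ are unbounded. This criterion fails for spheres and projective spaces. For these, the multiplicity theorems for Reeb flows in dimension $n\ge3$ that we know of assume nondegeneracy or conditions on the indices or actions, and give finite lower bounds; see \cite{am,ggm}.

When $\Sigma$ is the unit cosphere bundle of a Riemannian metric, Theorem \ref{main} asserts that there are infinitely many closed geodesics. This was proved for $S^2$ by Bangert \cite{bangert} and Franks \cite{franks}. In 2026 it was proved for all spheres in \cite{oai}, for the projective spaces by Chen, Deng and Zhang \cite{cdz1}, and for all finite fundamental groups by Chen, Deng and Zhang \cite{cdz} and by Wang \cite{wang}. The recent proofs work with sublevel sets of the energy on $LM$, and obtain their key length estimates by cutting loops into pieces. Neither tool is available when the fibers of $\Sigma$ are not convex. Theorem \ref{main} shows that the symmetry alone is responsible for the result.

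To describe the proof, suppose that $M$ is simply connected. We replace the sublevel sets of the energy by spaces $X_t$ of broken Hamiltonian trajectories. The fixed set of the cyclic group $C_p$ on $X_{pt}$ is $X_t$. The cohomology $B_t$ of $X_t$ changes only when $t$ crosses a period $c$, and the relative group $J_c$ is a direct sum of local groups $J_{c,\gamma}$, one for each closed characteristic $\gamma$ whose period divides $c$. We call such a structure a \emph{loop filtration} (Definition \ref{loopfil}). The system $B_t$ decomposes into intervals, called its bars.

We say that $M$ is \emph{monogenic over a field $\kk$} if $H^*(M;\kk)=\kk[z]/(z^{m+1})$ with $|z|=d$, and the Pontrjagin ring is
\begin{equation}\label{pont}
H_*(\Omega M;\kk)=\begin{cases}\kk[y],\quad |y|=n-1,& m=1,\\ \Lambda(w)\otimes\kk[y],\quad |w|=d-1,\ |y|=n+d-2,& m\ge2.\end{cases}
\end{equation}

\begin{theorem}\label{floer}
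Let $M$ be closed and simply connected, and let $\Sigma\subset T^*M$ be a fiberwise star-shaped hypersurface with finitely many closed characteristics.
\begin{enumerate}
\item $\Sigma$ determines a loop filtration over every field. It is reversible if $\Sigma$ is.
\item If $M$ is monogenic over $\kk$, there are constants $\chi,C>0$ such that every finite bar has length at most $C$, and every infinite bar of degree $q$ begins within distance $C$ of $\chi q$.
\end{enumerate}
\end{theorem}

The second ingredient is purely homotopy theoretic. For $\eps\in\bz/2$, write $H^\eps$ for the sum of the cohomology groups in degrees of parity $\eps$. Let $U_t\subset B_t$ be the image of $H^\eps(LM,M)$. Let $Q_c\subset J_c$ consist of the classes whose image in $B_t$, for $t$ just above $c$, lies in $U_t$.

\begin{theorem}\label{split}
Consider a loop filtration over $\bF_p$ whose finite bars have bounded length. Suppose that every class in $H^\eps(LM,M;\bF_p)$ lifts to $S^1$-equivariant cohomology. Then there are arbitrarily long intervals on which, for a suitable number $N$ of breaks, every period $c$ satisfies
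$$
Q_c=\bigoplus_\gamma\,(Q_c\cap J_{c,\gamma}).
$$
\end{theorem}

Time reversal permutes the closed characteristics freely. In the reversible case Theorem \ref{split} therefore says that $Q_c$ is a free module over the group ring of $\bz/2$, and we shall see that the topology of $LM$ does not allow this.

\medskip
Several of the ideas used here come from earlier work. Broken Hamiltonian trajectories go back to Chaperon \cite{chaperon}, and cyclic group actions on iterated sheaf kernels to Chiu \cite{chiu}. For closed geodesics, the second assertion in Theorem \ref{floer}(2) is the resonance theorem of Hingston and Rademacher \cite{hr} (see also \cite{cos}), the first is the filling estimate of \cite{oai}, and both were extended in \cite{cdz1,cdz,wang}. Our proof is different. It is modelled on the duality argument of Entov and Polterovich \cite{ep}, applied to a sheaf theoretic version of Rabinowitz loop homology \cite{cho}. The method of forcing equality in a Smith inequality by boundedness appears in \cite{cgg}, following Shelukhin \cite{shelukhin}. The monotone quantity of Proposition \ref{mono} is that of \cite[Proposition 2.2]{cdz}, adapted to finite cyclic groups. For $n\ge4$ the final comparison of traces in adjacent degrees is the one found in \cite{cdz,wang}, and we quote from \cite{cdz} the calculation of $H^*(LM,M)$ that it needs. Theorem \ref{split} lets us work with a single fixed prime, and at the prime $2$ it also settles the case $n=3$.

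\medskip
Section one introduces loop filtrations and proves Theorem \ref{split}. Section two constructs the loop filtration of a hypersurface and proves Theorem \ref{floer}. Section three combines the two to prove Theorem \ref{main}.

\section{The homotopy theory}

In sections one and two, $M$ is a closed, oriented, simply connected manifold of dimension $n\ge2$. Cohomology has coefficients in a field $\kk$, and for locally compact spaces it means sheaf cohomology. We identify $M$ with the constant loops in $LM$, and write $\rho$ for reversal of loops.

\subsection{Loop filtrations}

Fix an auxiliary Riemannian metric and a sufficiently small number $r>0$. If $d(x,x')\le r$, write
$$
x=\exp_m(-v/2),\qquad x'=\exp_m(v/2),\qquad v\in T_mM,
$$
where $m$ is the midpoint. For $N\ge3$ let $P_N$ be the compact space of polygons $(x_i)_{i\in\bz/N}$ with $d(x_i,x_{i+1})\le r$. Let $(m_i,v_i)$ describe the $i$-th side, and let $\bE_N\to P_N$ be the oriented vector bundle with fiber $\bigoplus_iT^*_{m_i}M$.

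The group $C_N$ acts on $\bE_N$ by shifting the indices. The involution $\rho$ acts by reversing the order of the vertices and multiplying the covectors by $-1$. Joining consecutive vertices by geodesics gives an equivariant map $(P_N,M)\to(LM,M)$. If $p$ divides $N$, the fixed set of $C_p$ in $\bE_N$ is $\bE_{N/p}$.

For a closed subset $X\subset\bE_N$ put
$$
H^q[X]=H_c^{q+nN}(X\setminus\bE_N|_M).
$$
Pullback to $P_N$, the Thom isomorphism, and restriction to $X$ define a map
$$
\mu:H^*(LM,M)\longrightarrow H^*[X].
$$
The same definitions apply in Borel equivariant cohomology. If $X$ is $\rho$-invariant, we multiply the action of $\rho$ on $H^*[X]$ by the sign with which $\rho$ acts on the orientation of $\bE_N$. Then $\mu$ commutes with $\rho$.

Suppose given finite dimensional graded vector spaces $B_t$, with restriction maps $B_{t'}\to B_t$ for $t'\ge t$, which vanish for small $t$ and are locally constant off a closed discrete set. Such a system is a direct sum of one dimensional systems supported on intervals, its \emph{bars}. Let $V_t$ be the intersection of the images of the maps $B_{t'}\to B_t$. Its codimension in $B_t$ is the number of finite bars containing $t$.

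\begin{definition}\label{loopfil}
A loop filtration consists of a finite set $\cO$, positive numbers $T_\gamma$ for $\gamma\in\cO$, a number $\tau_0>0$, and for each $N$ an increasing family of closed $C_N$-invariant subsets $X^N_t\subset\bE_N$, $0\le t<N\tau_0$. Put $\cO_c=\{\gamma:c\in T_\gamma\bz\}$. Call $c>0$ a period if $\cO_c\neq\emptyset$, and regular otherwise. We require the following.
\begin{enumerate}
\item[(L1)] If $p$ divides $N$, the $C_p$-fixed set of $X^N_{pt}$ is $X^{N/p}_t$.
\item[(L2)] Up to isomorphism the system $B_t=H^*[X^N_t]$ is independent of $N$. For regular $t$ it is locally constant, finite dimensional, and of Euler characteristic zero, and it vanishes for small $t$. The number of infinite bars of degree $q$ is $\dim H^q(LM,M)$. For regular $t$ in any bounded range, the image of $\mu$ is $V_t$ once $N$ is large.
\item[(L3)] Let $c_-<c<c_+$ be regular values close to a period $c$. The relative cohomology $J_c$ of $(X^N_{c_+},X^N_{c_-})$ is a direct sum $\bigoplus_{\gamma\in\cO_c}J_{c,\gamma}$, and so is its $C_p$-equivariant version. These decompositions are respected by the forgetful map and by multiplication by equivariant classes of $P_N$. Restriction to the fixed set maps the summand of $\gamma$ at level $c$ to the summand of $\gamma$ at level $c/p$, or to zero if $\gamma\notin\cO_{c/p}$.
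\item[(L4)] The dimensions of the $J_c$ are bounded.
\end{enumerate}
It is reversible if the sets $X_t^N$ are $\rho$-invariant, and $\rho$ permutes the summands $J_{c,\gamma}$ according to a fixed point free involution of $\cO$.
\end{definition}

Note that if $pt$ is regular then so is $t$, and that $\dim J_c$ is the number of endpoints of bars at $c$.

\subsection{A monotone quantity}

For the rest of this section assume the hypotheses of Theorem \ref{split}. Thus $\kk=\bF_p$, where $p=2$ is allowed. Put $G=C_p$ and $F=H^\eps(LM,M)$. The ring $H^*(BG)$ is free of rank two over $H^*(BS^1)=\kk[u]$, and ranks will always be taken over $\kk[u]$. Iteration of loops identifies $LM$ with $LM^G$.

\begin{lemma}\label{restrict}
Restriction to the fixed set maps $H^\eps_{S^1}(LM,M)$ into
$$
F\otimes\kk[u]\subset H^*(LM,M)\otimes H^*(BG)=H_G^*(LM^G,M).
$$
\end{lemma}

\begin{proof}
Let $Y=(LM^G,M)$. By the Leray--Hirsch theorem, $H_G^*(Y)$ is the direct sum of the $\kk[u]$-module $H^*_{S^1}(Y)$ and a shifted copy of it. Since $G$ acts trivially on $Y$, it follows that $H^*_{S^1}(Y)$ is free. So any homogeneous lifts of a basis of $H^*(Y)$ form a basis of $H^*_{S^1}(Y)$. Now $Y$, with its action of $S^1/G$, is a copy of $(LM,M)$. By hypothesis the basis elements $\beta$ of parity $\eps$ therefore have lifts pulled back from $H^*_{S^1/G}(Y)$. These restrict to $\beta\otimes1$ in $H^*_G(Y)$, and they generate $H^\eps_{S^1}(Y)$.
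\end{proof}

Choose $S^1$-equivariant lifts of a homogeneous basis of $F$. Let $\Gamma=C_{p^a}$ be a subgroup of $C_N$ containing $G$, and regard $F$ as a complex with zero differential and trivial action. The lifts, followed by $\mu$, define a morphism in the derived category of $\kk[\Gamma]$-modules from $F$ to the complex computing $B_t$. Let $Z_t$ be the cohomology of the fiber of this morphism, and let $\cZ_t$ be its $G$-equivariant cohomology. Put $\cH_t=H_G^*[X^N_t]$, and let
$$
U_t\subset B_t\quad\text{and}\quad W_t\subset\cH_t
$$
be the images of $F$ and of $F\otimes H^*(BG)$. Up to a shift of degree on the left, there are exact sequences
\begin{equation}\label{fiber}
0\to B_t/U_t\to Z_t\to F,\qquad 0\to\cH_t/W_t\to\cZ_t\to F\otimes H^*(BG).
\end{equation}

A generator of $\Gamma$ acts unipotently, so $G$ acts trivially on every $\Gamma$-module of dimension at most $p^{a-1}$. The spaces $B_t$ do not depend on $N$, and $Z_t=F$ in high degrees. Hence for $t$ in a given bounded range we can choose $a$, and then $N$, so that $G$ acts trivially on $B_t$ and $Z_t$. We always make such a choice, and we take $N$ large enough for (L2) to apply to both $N$ and $N/p$.

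For regular $t$ define
$$
\df(t)=\dim B_t-2\dim U_t.
$$
By (L2) this is twice the number of finite bars of parity $\eps$ containing $t$. In particular it does not depend on $N$. Each of these bars ends within a bounded distance of $t$, and there are boundedly many periods in an interval of bounded length. So by (L4) the function $\df$ is bounded.

The Thom class of $\bE_N$ restricts on the fixed set to the Thom class of $\bE_{N/p}$, multiplied by the equivariant Euler class $\mathrm{Eu}$ of the complementary bundle. That bundle has no nonzero fixed vectors, so $\mathrm{Eu}$ is invertible once $u$ is inverted. The localization theorem and (L1) identify
\begin{equation}\label{local}
\cH_{pt}[u^{-1}]\cong B_t\otimes H^*(BG)[u^{-1}].
\end{equation}

\begin{proposition}\label{mono}
If $pt$ is regular then $\df(pt)\ge\df(t)$. If equality holds, then
\begin{enumerate}
\item $\cH_{pt}/W_{pt}$ has no $u$-torsion;
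\item the isomorphism (\ref{local}) takes $W_{pt}[u^{-1}]$ onto $\mathrm{Eu}\cdot\bigl(U_t\otimes H^*(BG)[u^{-1}]\bigr)$;
\item the forgetful map $\cZ_{pt}\to Z_{pt}$ is onto.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\cH=\cH_{pt}$ and $W=W_{pt}$. For a complex with $G$-action, the cone of $u$ on its equivariant cochains computes the cohomology of the mapping torus of a generator of $G$. Let $\tilde B$ be this cohomology for $X^N_{pt}$. The Gysin and Wang sequences read, up to shifts,
$$
0\to\cH/u\cH\to\tilde B\to\ker(u|\cH)\to0,\qquad 0\to B_{pt}\to\tilde B\to B_{pt}\to0 .
$$
In particular $\cH$ is finitely generated. Its rank is $2\dim B_t$ by (\ref{local}). Since $\dim\cH/u\cH=\rank\cH+\dim\ker(u|\cH)$, we obtain
$$
\dim\ker(u|\cH)=\dim B_{pt}-\dim B_t .
$$

Compare these two sequences with the corresponding ones for $F$, on whose equivariant cohomology $u$ is injective. The image of $W$ in $\tilde B$ contains the copy of $U_{pt}$ on the left of the Wang sequence, and maps onto the copy on the right. So the map $W/uW\to\tilde B$ has rank at least $2\dim U_{pt}$. On the other hand, Lemma \ref{restrict} shows that (\ref{local}) maps $W[u^{-1}]$ into the module named in (2). So $\rank W\le2\dim U_t$. Therefore
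$$
\dim B_{pt}-\dim B_t=\dim\ker(u|\cH)\ \ge\ \dim\ker(u|W)=\dim W/uW-\rank W\ \ge\ 2\dim U_{pt}-2\dim U_t ,
$$
which is the required inequality.

Suppose that equality holds. Then $\rank W=2\dim U_t$, which gives (2). Moreover $\ker(u|\cH)\subset W$, and $W/uW\to\cH/u\cH$ is injective. If $u\beta\in W$, the second fact gives $u\beta=u\beta'$ with $\beta'\in W$, and the first gives $\beta-\beta'\in W$. This proves (1).

By (1) and (\ref{fiber}), $u$ is injective on $\cZ_{pt}$. The Gysin and Wang sequences now show that $\cZ_{pt}$ maps onto the $G$-invariants in $Z_{pt}$, which are all of $Z_{pt}$.
\end{proof}

\subsection{The splitting theorem}

\begin{proof}[Proof of Theorem \ref{split}]
The function $\df$ is bounded, integer valued, and locally constant on the regular values. Choose a bounded open interval $I$ of regular values on which it takes its maximum. By Proposition \ref{mono}, it takes its maximum at every regular value in $p^iI$, for all $i\ge0$. So the three conclusions of that proposition hold at every regular value in $p^iI$ when $i\ge1$.

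Fix $i_0$, and take $N_0$ so large, and divisible by so high a power of $p$, that the conventions above hold for $N=p^iN_0$ and the levels in $p^iI$, for all $i\le i_0$. We prove by induction on $i\le i_0$ that $Q_c$ splits for every period $c\in p^iI$, when $N=p^iN_0$. Here a subspace \emph{splits} if it is the direct sum of its intersections with the summands in (L3). For $i=0$ there are no periods to consider.

Let $i\ge1$. Let $\cJ_c$ be the equivariant version of $J_c$, and let $\cQ_c\subset\cJ_c$ be the preimage of $W_{c_+}$. By conclusion (1), a class lies in $\cQ_c$ if and only if its image lies in $W_{c_+}[u^{-1}]$ after localization. By conclusion (2), this happens if and only if its restriction to the fixed set lies in
$$
\mathrm{Eu}\cdot\bigl(Q_{c/p}\otimes H^*(BG)[u^{-1}]\bigr).
$$
Here $J_{c/p}=Q_{c/p}=0$ if $c/p$ is regular. The displayed module splits, by induction and (L3). Hence $\cQ_c$ splits.

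Finally, consider the exact sequences
$$
\cZ_{c_-}\to\cJ_c\to\cZ_{c_+}[1],\qquad Z_{c_-}\to J_c\to Z_{c_+}[1].
$$
By (\ref{fiber}), the kernels of the second maps are $\cQ_c$ and $Q_c$. So these are the images of $\cZ_{c_-}$ and $Z_{c_-}$. By conclusion (3) at the level $c_-$, the forgetful map takes $\cQ_c$ onto $Q_c$. It respects the decompositions, so $Q_c$ splits.

The length of $p^{i_0}I$ tends to infinity with $i_0$, and the theorem follows.
\end{proof}

\section{The Floer theory}

In this section $\Sigma=H^{-1}(1)$ is a fiberwise star-shaped hypersurface whose set $\cO$ of closed characteristics is finite, and $T_\gamma$ is the minimal period of $\gamma$.

\subsection{Broken trajectories}

\begin{lemma}\label{gen}
For some $\tau_0>0$ there is a smooth family of functions $h_\tau$, $|\tau|\le\tau_0$, on the complement of the zero section in $T^*M$, homogeneous of degree one, with $h_\tau=\tau H+O(\tau^2)$, such that
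$$
S_\tau(x,x',\xi)=\langle\xi,v\rangle-h_\tau(m,\xi),\qquad\xi\in T^*_mM,
$$
generates $\phi_\tau$. That is, the graph of $\phi_\tau$ consists of the pairs $(x,-\p_xS_\tau)$, $(x',\p_{x'}S_\tau)$ taken at the points where $\p_\xi S_\tau=0$. If $H$ is even in $\xi$, then so is $h_\tau$.
\end{lemma}

\begin{proof}
Let $\Lambda_\tau=\{(x,-\eta;x',\eta'):(x',\eta')=\phi_\tau(x,\eta)\}$, a conic Lagrangian submanifold of $T^*(M\times M)$. In the coordinates $(m,v)$ write the Liouville form as $\zeta\,dm+\xi\,dv$. The functions $(m,\xi)$ are global coordinates on $\Lambda_0$, and hence on $\Lambda_\tau$ for small $\tau$. Let $h_\tau$ be the restriction of $\langle\xi,v\rangle$ to $\Lambda_\tau$. The Liouville form vanishes on $\Lambda_\tau$, so $dh_\tau=v\,d\xi-\zeta\,dm$. This says exactly that $S_\tau$ generates $\Lambda_\tau$.

Since $v=\tau\p_\xi H+O(\tau^2)$, Euler's identity gives $h_\tau=\tau H+O(\tau^2)$. If $H$ is even, then $\Lambda_\tau$ is invariant under the exchange of the two factors. This exchange acts by $(m,v,\xi)\mapsto(m,-v,-\xi)$, so $h_\tau$ is even.
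\end{proof}

Extend $h_\tau$ by zero to the zero section. After shrinking $\tau_0$, there are constants $0<a<b$ with $b\tau_0<r/2$ such that
$$
a|\xi|\le\p_\tau h_\tau\le b|\xi|,\qquad|\p_\xi h_\tau|\le b|\tau|,\qquad|\p_{x'}S_\tau|\ge|\xi|/2 .
$$
In the last inequality $\xi$ is moved by parallel transport, and we use that $r$ is small. Define
$$
F_t(x,\xi)=\sum_{i\in\bz/N}S_{t/N}(x_i,x_{i+1},\xi_i),\qquad X^N_t=\{F_t\le0\}\subset\bE_N .
$$
These closed sets are $C_N$-invariant, increase with $t$, and satisfy (L1). They are $\rho$-invariant if $\Sigma$ is reversible. Their one point compactifications, desuspended by the fibers of $\bE_N$, play the role of the filtered Floer homotopy type. We shall not need to compare them with the construction by holomorphic curves.

Let $Y_t$ be the intersection of $X_t^N$ with the unit sphere bundle of $\bE_N$. There the equation $F_t=0$ defines $t$ as a Lipschitz function $\cT$, whose sublevel sets are the $Y_t$. It is smooth where all $\xi_i\ne0$. Since $X_t^N$ is conical, $J_c$ is the cohomology of $(Y_{c_+},Y_{c_-})$, shifted by $nN-1$.

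\begin{proposition}\label{morse}
The groups $H^*[X^N_t]$ are locally constant at regular values, vanish for small $t$, and satisfy (L3). If $\Sigma$ is reversible, $\rho$ permutes the summands according to a fixed point free involution of $\cO$.
\end{proposition}

\begin{proof}
Consider a point of the sphere bundle with $F_t=0$, where $t>0$. There are three cases.

If some $|v_i|\ge r/2$, then $F_t$ decreases at a definite rate when $\xi_i$ moves in the direction dual to $-v_i$. This vector field is vertical, and this case covers the boundary of $P_N$.

Otherwise, suppose that some $\xi_i=0$. Choose $i$ with $\xi_i=0$ and $\xi_{i-1}\ne0$. The derivative of $F_t$ in $x_i$ is continuous near the point, and is nonzero because $|\p_{x'}S_\tau|\ge|\xi|/2$.

In the remaining case $F_t$ is smooth. By Lemma \ref{gen}, $dF_t=0$ exactly when the $N$ trajectories described by the summands fit together into a closed orbit of period $t$. So the critical set of $\cT$ at level $c$ is a disjoint union of $C_N$-invariant circles, one for each $\gamma\in\cO_c$. Differentiating the same equations identifies the kernel of the Hessian of $\cT$ with the kernel of $d\phi_c-1$ on $T\Sigma$.

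A partition of unity now gives a flow which strictly decreases $\cT$ away from the critical circles. This proves local constancy. Over a nonconstant polygon the fiber of $X^N_0$ is a closed half-space, so $H^*[X^N_0]=0$. By continuity of sheaf cohomology, $H^*[X^N_t]=0$ for small $t$.

The cohomology of $(Y_{c_+},Y_{c_-})$ is that of $\cT^{-1}(c)$ with coefficients in $R\Gamma_{\{\cT\ge c\}}\kk$. The flow shows that the restriction of this complex to $\cT^{-1}(c)$ is supported on the critical circles. Thus $J_c$ is the direct sum of the groups
$$
J_{c,\gamma}=\varinjlim H^{*+nN-1}(\mathcal N,\mathcal N\cap\{\cT<c\}),
$$
where $\mathcal N$ runs over the neighborhoods of the circle of $\gamma$. The isomorphism is induced by equivariant inclusions, so it holds equivariantly too, and it has the compatibilities listed in (L3).

Let $\iota(x,\xi)=(x,-\xi)$. In the reversible case $\iota\phi_t\iota=\phi_{-t}$, and $\rho$ takes the circle of $\gamma$ to that of $\iota\gamma$. If $\iota\gamma=\gamma$, then $\iota\gamma(s)=\gamma(s_0-s)$ for some $s_0$, and $\gamma(s_0/2)$ is fixed by $\iota$. This is impossible on $\Sigma$.
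\end{proof}

\subsection{Sheaf kernels and the loop space}

Guillermou, Kashiwara and Schapira \cite{gks} associate to $\phi_t$ a complex of sheaves $K$ on $M\times M\times\br$. Over any open interval containing $0$, it is the unique locally bounded complex whose slice $K_0$ is $\kk_\Delta$ and whose microsupport, off the zero section, lies in the conic Lagrangian swept out by the graphs of the $\phi_t$. One has $K_s\circ K_t\cong K_{s+t}$. Since $H>0$, there are continuation maps $K_s\to K_t$ for $s\le t$.

\begin{lemma}\label{trace}
There are isomorphisms $R\Gamma_c(X^N_t)[nN]\cong R\Gamma(M;K_{-t}|_\Delta)$ which take restriction maps to continuation maps.
\end{lemma}

\begin{proof}
Let $L$ be the direct image with compact supports, along the variable $\xi$, of $\kk_{\{S_\tau\le0\}}[n]$. It is a complex on $\{d(x,x')<r\}\times(-\tau_0,\tau_0)$. If $|v|>b|\tau|$, then $S_\tau$ is strictly monotone in the direction dual to $v$, and the fiber of $\{S_\tau\le0\}$ is homeomorphic to a closed half-space. So $L$ vanishes there. Thus $L$ extends by zero over $M\times M$, and $L_0=\kk_\Delta$.

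Up to a constant sheaf and a shift, $L$ is the proper direct image of the constant sheaf on $\{S_\tau\le0,\ |\xi|=1\}$. By \cite[Proposition 5.4.4]{ks} and Euler's identity, its nonzero microsupport lies in the set of covectors $-dS$ taken at points where $\p_\xi S=0$. Lemma \ref{gen} and uniqueness give $L_\tau\cong K_{-\tau}$, as families in $\tau$. The slices of $\{S_\tau\le0\}$ increase with $\tau$, and the continuation maps are the restrictions between them.

Composing $N$ times identifies $R\Gamma(M;K_{-t}|_\Delta)$ with $R\Gamma_c(X')[nN]$. Here $X'\subset X^N_t$ is the set on which each summand $f_i$ of $F_t$ is nonpositive. It remains to compare $X'$ with $X_t^N$ over a fixed polygon. The homotopy
$$
\xi_i\longmapsto\bigl(1-s+s\max(f_i,0)/|\xi_i|\bigr)\,\xi_i,\qquad0\le s\le1,
$$
preserves both of the open sets $\{\sum f_i>0\}\subset\{\max f_i>0\}$, and ends by mapping the larger into the smaller. So this inclusion is a homotopy equivalence. By Poincar\'e duality their closed complements have the same cohomology with compact supports.
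\end{proof}

\begin{proof}[Proof of Theorem \ref{floer}(1)]
It remains to finish checking (L2), and to check (L4). By Lemma \ref{trace}, $B_t$ is the cohomology of the fiber of $R\Gamma(K_{-t}|_\Delta)\to R\Gamma(K_0|_\Delta)$, so it is independent of $N$.

For regular $t$, $B_t$ is the cohomology of a pair of compact topological manifolds with boundary. It is therefore finite dimensional, and its Euler characteristic does not depend on $\kk$. Let $l$ be a prime so large that $B_{t/l}=0$, and take $N$ divisible by $l$. Then (L1) and Floyd's congruence show that the Euler characteristic is divisible by $l$. This holds for all large $l$, so it is zero.

Next, $X^N_t$ lies between the two sets obtained by replacing $h_\tau$ with $a\tau|\xi|$ and with $b\tau|\xi|$. The second of these contains the whole fiber over a polygon whose sides all have length at most $bt/N$. Over any other polygon its fiber is the complement of a nonempty open convex cone, and has no cohomology with compact supports. The first set has the same description with $a$ in place of $b$. The polygons with sides at most $s/N$ form a deformation retract of the space $L_sM$ of loops with Lipschitz constant at most $s$. We obtain maps
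$$
H^*(LM,M)\to H^*(L_{bt}M,M)\to B_t\to H^*(L_{at}M,M),
$$
in which the first two compose to $\mu$, and the last two interleave the two inverse systems. The system $H^*(L_sM,M)$ has limit $H^*(LM,M)$, and its maps between distinct levels have finite rank. The remaining assertions of (L2) follow.

For (L4) we use the argument of Gromoll and Meyer \cite{gm}. For each commensurability class of the numbers $T_\gamma$, fix a small step $\tau<\tau_0$ of which they are all integer multiples. Since $\dim J_c$ is independent of $N$, we may compute it with $N=c/\tau$. Let $c=kT_\gamma$. Let $k_0$ be the least common multiple of the orders of those eigenvalues of $d\phi_{T_\gamma}$ along $\gamma$ which are $k$-th roots of unity. Then $k_0$ divides $k$, it takes only finitely many values, and
$$
\ker(d\phi_{kT_\gamma}-1)=\ker(d\phi_{k_0T_\gamma}-1).
$$
The fixed set of $C_{k/k_0}$ contains the circle of $\gamma$, and it is the model with $k_0T_\gamma/\tau$ breaks. By invariance, the derivative of $\cT$ normal to this fixed set vanishes. By the equality of the kernels, the normal Hessian is nondegenerate along the circle. The Morse lemma with parameters and the Thom isomorphism now identify $J_{c,\gamma}$ with $J_{k_0T_\gamma,\gamma}$, up to a shift and a twist by the orientation character of the negative normal bundle. Only finitely many such groups occur, and each is finite dimensional, being computed by a Gromoll--Meyer pair.
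\end{proof}

\subsection{Resonance}

Now suppose that $M$ is monogenic over $\kk$. We regard $K_t$ as an autoequivalence of the derived $\infty$-category of sheaves on $M$, and write $\delta_x$ for the skyscraper sheaf at $x$. We use the following facts from \cite{gks} and \cite{kuo}.

\begin{enumerate}
\item[(K1)] The continuation maps are compatible with the isomorphisms $K_sK_t\cong K_{s+t}$, and are isomorphisms on locally constant sheaves. By uniqueness, $K_t$ commutes with tensoring by a locally constant sheaf. For $t$ in a compact interval, the stalks of the kernels lie in a bounded range of degrees.
\item[(K2)] The functors $K_\infty=\varinjlim K_t$ and $K_{-\infty}=\varprojlim K_t$ are left and right adjoint, respectively, to the inclusion of the locally constant sheaves.
\item[(K3)] Let $K^g$ be the kernel for the Hamiltonian $|\xi|$. For $t\ge0$ there are maps $K^g_{at}\to K_t\to K^g_{bt}$, compatible with continuation. For small $t>0$ one has $K^g_t=\kk_{\{d(x,x')<t\}}[n]$. By composition and Poincar\'e duality, the stalk of $K^g_t[-n]$ at $(x,x')$, for any $t>0$, computes the homology of the space of paths of length less than $t$ joining these points.
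\end{enumerate}

We shall pass back and forth between germs and morphisms. A germ $g\in H^q(\cG_x)$ extends over a small ball $B$. Composing with the fundamental class $\delta_x\to\kk_B[n]$ gives a morphism $g^\natural:\delta_x\to\cG[q+n]$. For locally constant $\cG$ this correspondence is bijective. By (K3), the continuation map $\delta_x\to K_1\delta_x$ equals $g_0^\natural$ for some germ $g_0$. So a morphism $f:\delta_x\to\cG[q+n]$ gives a germ $K_1(f)(g_0)$ of $K_1\cG$, whose associated morphism is $f$ followed by continuation. Thus a morphism can be replaced by a germ at the cost of raising the level by one.

Fix a base point $o$ and put $\delta=\delta_o$. Below, the constants $C$ may change from line to line, but they do not depend on $i$, $j$, $t$ or $x$.

\begin{lemma}\label{zero}
\begin{enumerate}
\item For every $C$ there is $C'$ such that, for all $x$, any morphism $\delta_x\to K_C\delta_x$ of degree zero which vanishes in $K_\infty\delta_x$ already vanishes in $K_{C'}\delta_x$.
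\item There are $C,C'$ such that, for all $x$, the continuation map $\delta_x\to K_{C'}\delta_x$ factors through $K_C\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
After passing to germs and using (K3), statement (1) reduces to the fact that based loops of bounded length in $M$ can be contracted through based loops of uniformly bounded length. For (2), short paths between $x$ and $o$ give morphisms $\delta_x\to K_C\delta$ and $\delta\to K_C\delta_x$ of degree zero. They become isomorphisms under $K_\infty$, and after rescaling one of them these isomorphisms are mutually inverse. Apply (1) to the difference between their composite and the continuation map.
\end{proof}

By (K2), $K_\infty\delta$ corepresents a shift of the stalk functor on locally constant sheaves. Hence
$$
A_q=\Hom^{-q}(\delta,K_\infty\delta)=\Hom^{-q}(K_\infty\delta,K_\infty\delta)
$$
is the Pontrjagin ring (\ref{pont}), up to the order of multiplication. For a nonzero homogeneous $\alpha\in A$, let $c(\alpha)$ be the infimum of those $t$ for which $\alpha$ comes from a germ of $K_t\delta$ at $o$. It is finite because stalks commute with colimits. It is nonnegative because the stalk of $\delta$ lies in degree zero, while that of $K_\infty\delta$ lies in degrees at most $-n$.

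Put $e=|y|$ and $c_j=c(y^j)$. For $j\ge1$ let $y'_j$ be the generator of $A_{je+1-n}$. Thus $y'_j=y^{j-1}$ if $m=1$, and $y'_j=wy^{j-1}$ if $m\ge2$.

\begin{lemma}\label{sub}
One has $c_{i+j}\le c_i+c_j+C$ and $c_j\le c(y'_j)+C$.
\end{lemma}

\begin{proof}
The first inequality follows by composing morphisms. It implies the second when $m=1$.

Let $m\ge2$, and let $E$ be the locally constant sheaf $\cone(z:\kk_M[-d]\to\kk_M)$. Tensor a representative $\delta\to K_t\delta[-q]$ of $\alpha\in A_q$ with $E$. By (K1) the result is a $2\times2$ matrix of morphisms from $\delta$ to shifts of $K_t\delta$. The tensor product of locally constant sheaves corresponds to the coproduct of $H_*(\Omega M)$. So the off-diagonal entry represents $\pm\sigma\cap\alpha$, where $\sigma\in H^{d-1}(\Omega M)$ is the cohomology suspension of $z$.

Cap product with $\sigma$ is a derivation. It is nonzero on $w$, and it kills $y$ because $A_{n-1}=0$. Hence $\sigma\cap y'_j$ is a nonzero multiple of $y^{j-1}$, and $c_{j-1}\le c(y'_j)+C$. Now use the first inequality.
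\end{proof}

The key point is that $y^j$ has an inverse modulo locally constant sheaves, at a level within a bounded distance of $-c_j$. For $s\in\br\cup\{\infty\}$ put
$$
R_s=\cone(K_{-\infty}\delta\to K_s\delta),\qquad\text{so that}\quad K_tR_s\cong R_{s+t}.
$$

\begin{proposition}\label{inverse}
There are constants $\ell>0$ and $C$ such that, for all $j\ge1$, one has $|c_j-j\ell|\le C$, and the natural map $\delta\to R_C$ factors through $K_{c_j+1}\delta[-je]$.
\end{proposition}

\begin{proof}
Morphisms into a skyscraper sheaf are dual to germs. So for $s\le\infty$,
\begin{equation}\label{dual}
\Hom^q(\delta,K_{-s}\delta)=\Hom^q(K_s\delta,\delta)=H^{-q}\bigl((K_s\delta)_o\bigr)^*,
\end{equation}
compatibly with continuation. For $s=\infty$ this group is $(A_{q-n})^*$, which vanishes for $q\le1$. Consequently
\begin{equation}\label{low}
\Hom^q(\delta,R_s)=\Hom^q(\delta,K_s\delta)\qquad\text{for } q\le0 .
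\end{equation}

The sheaf $R_\infty$ is locally constant, so $A$ acts by precomposition on $\Hom^*(\delta,R_\infty)=\Hom^*(K_\infty\delta,R_\infty)$. We claim that $y$ acts bijectively. The continuation maps are isomorphisms on global sections, since $K_t$ fixes $\kk_M$. As $M$ is compact, it follows that $R\Gamma(M;R_\infty)=0$. The cone of $y$ on $K_\infty\delta$ is locally constant, with finite dimensional stalk by (\ref{pont}). Since $M$ is simply connected, this cone is a finite extension of shifts of $\kk_M$. It therefore has no morphisms of any degree to $R_\infty$, which proves the claim.

Let $\eta_j\in\Hom^{je+1}(\delta,K_{-\infty}\delta)$ be dual to $y'_j$, and put $s_j=c(y'_j)-1$. By (\ref{dual}) and the definition of $c(y'_j)$, the class $\eta_j$ maps to zero in $\Hom^*(\delta,K_{-s_j}\delta)$. It is therefore the boundary of a morphism
$$
\psi_j:\delta\to R_{-s_j}[je],
$$
and the image of $\psi_j$ in $\Hom^*(\delta,R_\infty)$ is nonzero. By Lemma \ref{sub}, $s_j\ge c_j-C$.

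For $i\ge0$, represent $y^{i+j}$ at the level $t=c_{i+j}+1$, and form the composite
$$
\theta_{i,j}:\ \delta\longrightarrow K_t\delta[-(i+j)e]\xrightarrow{\ K_t\psi_j\ }R_{t-s_j}[-ie].
$$
By the claim its image in $\Hom^*(\delta,R_\infty)$ is nonzero. By (\ref{low}) it lifts to $K_{t-s_j}\delta$, and represents a nonzero multiple of $y^i$. Hence $c_i\le c_{i+j}-c_j+C$. Together with Lemma \ref{sub} this shows that $|c_{i+j}-c_i-c_j|$ is bounded, so $|c_j-j\ell|\le C$ for some $\ell$. By the last part of (K1), $c_j\to\infty$, and so $\ell>0$.

Finally take $i=0$. Then $t-s_j\le C$. After rescaling, $\theta_{0,j}$ lifts to a morphism $\delta\to K_C\delta$ representing $1\in A$. By Lemma \ref{zero}(1), this agrees with the continuation map at a level independent of $j$. This is the required factorization.
\end{proof}

\begin{proof}[Proof of Theorem \ref{floer}(2)]
For $L>0$, let $\cW_t$ be the fiber of $K_{-t-L}\to K_{-t}$. As a functor, $\cW_t$ kills locally constant sheaves, and $\cW_tK_s\cong\cW_{t-s}$. In particular $\cW_tR_s\cong\cW_{t-s}\delta$. Apply $\cW_t$ to the factorizations in Lemma \ref{zero}(2) and Proposition \ref{inverse}. We obtain constants $C$ and $D$, independent of $L$, such that the continuation map
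$$
\cW_t\delta_x\longrightarrow\cW_{t-D}\delta_x\quad\text{factors through}\quad\cW_{t-c_j-C}\,\delta\,[-je]
$$
for all $t$, $x$ and $j\ge1$.

Put $\chi=\ell/e$ and $L=(n+1)D+1$. Given $t\ge0$, choose $j\ge1$ with $|t-j\ell|\le\ell$. Then $t-c_j$ is bounded. By (K1), the stalks of the intermediate sheaf lie in degrees within a bounded distance of $je$. So the map of complexes $\cW_t|_\Delta\to\cW_{t-D}|_\Delta$ vanishes on the cohomology sheaf of degree $q$ unless $|t-\chi q|\le C$.

The hypercohomology spectral sequence on $M$ has at most $n+1$ nonzero columns, and a map which vanishes on the relevant cohomology sheaves raises its filtration. Composing $n+1$ continuation maps, and enlarging $C$, we find that
\begin{equation}\label{window}
H^q(M;\cW_{t+(n+1)D}|_\Delta)\to H^q(M;\cW_t|_\Delta)\quad\text{is zero unless}\quad|t-\chi q|\le C .
\end{equation}

By Lemma \ref{trace}, the target of (\ref{window}) is the relative cohomology of $(X_{t+L},X_t)$. Consider a bar of degree $q$ and length greater than $3L$, with a finite endpoint $c\ge2L$. There is a $t\ge0$ such that both of the intervals of length $L$ occurring in (\ref{window}) contain $c$ in their interiors. Neither contains the other endpoint of the bar. The map (\ref{window}) is then nonzero in degree $q$ or $q+1$, so $|c-\chi q|$ is bounded. Only finitely many bars have an endpoint below $2L$, so the same bound holds for those after it is enlarged. Thus every finite endpoint of a bar of length greater than $3L$ lies within a fixed distance of $\chi q$. Both assertions follow.
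\end{proof}

\section{Closed characteristics and the free loop space}

We now prove Theorem \ref{main}. For a vector space with an action of $\rho$ over a field of odd characteristic, let $\tr$ denote the dimension of the $+1$ eigenspace minus that of the $-1$ eigenspace. This integer is additive in exact sequences, and vanishes on free $\kk[\rho]$-modules. We need two known calculations, which involve only the topology of $M$.

\begin{proposition}\label{known}
Let $M$ be closed and simply connected of dimension $n\ge4$, with $H^*(M;\mathbb Q)$ generated by one class of degree $d$. Let $\eps\equiv d-1 \pmod 2$. For every sufficiently large prime $p$ the following hold.
\begin{enumerate}
\item \textup{(\cite[Lemma 2.1, Corollary 2.5 and Lemma 2.9]{wang})} $M$ is monogenic over $\bF_p$.
\item \textup{(\cite[Proposition 3.1]{cdz})} Every class in $H^\eps(LM,M;\bF_p)$ lifts to $S^1$-equivariant cohomology. For all $q$ in an infinite arithmetic progression of degrees of parity $\eps$,
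$$
\tr H^q(LM,M;\bF_p)\ne\tr H^{q-1}(LM,M;\bF_p).
$$
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\Sigma$ is reversible and has finitely many closed characteristics. The same is true of its lift to the universal cover, so we may assume that $M$ is simply connected. By McLean's theorem \cite{mclean}, the rational Betti numbers of $LM$ are bounded. By the theorem of Vigu\'e-Poirrier and Sullivan \cite{vs}, $H^*(M;\mathbb Q)$ is then generated by a single class.

\medskip\noindent\emph{The case $n=2$.}
Here $\Sigma\cong\br P^3$. A Reeb flow on a closed connected three-manifold whose contact structure has torsion first Chern class has two or infinitely many simple closed orbits \cite{cghhl2}. If it has exactly two, the ratio of their periods is irrational \cite[Theorems 1.2 and 1.5]{cghhl1}. But in our situation the two orbits would be $\gamma$ and $\iota\gamma$, which have the same period.

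\medskip
For $n\ge3$ we apply Theorems \ref{floer} and \ref{split}. If $n\ge4$, take $p$ odd and $\eps$ as in Proposition \ref{known}. If $n=3$, take $p=2$ and $\eps=0$. In that case $M$ is homotopy equivalent to the group $S^3$, so it is monogenic over $\bF_2$. Let $\bar\Omega=LS^3/S^3$ be the quotient by left multiplication. It is homeomorphic to $\Omega S^3$, and there is an $O(2)$-equivariant map
$$
(LM,M)\longrightarrow(\bar\Omega,*).
$$
Since $LS^3\cong S^3\times\Omega S^3$, this map identifies $\tilde H^*(\bar\Omega)$ with the even part of $H^*(LM,M)$. The cohomology of $\bar\Omega$ lies in even degrees, so its Borel spectral sequence collapses. This verifies the lifting hypothesis of Theorem \ref{split}.

In both cases we obtain arbitrarily long intervals $[t_1,t_2]$, with regular endpoints, on which every $Q_c$ splits. The subspace $Q_c$ is $\rho$-invariant, and $\rho$ permutes the summands $J_{c,\gamma}$ freely. Hence, for every period $c\in[t_1,t_2]$,
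\begin{equation}\label{free}
Q_c\ \text{ and }\ J_c/Q_c\ \text{ are free $\kk[\rho]$-modules in each degree.}
\end{equation}

The number of finite bars containing $t_1$ or $t_2$ is bounded, independently of the interval. By Theorem \ref{floer}(2), all but a bounded number of the degrees $q$ between $t_1/\chi$ and $t_2/\chi$ therefore satisfy
\begin{equation}\label{middle}
B^i_{t_1}=0\quad\text{and}\quad\mu:H^i(LM,M)\xrightarrow{\ \cong\ }B^i_{t_2},\qquad\text{for } i=q-1,\ q .
\end{equation}
Taking the interval long enough, we fix such a $q$. For $n\ge4$ we take it in the progression of Proposition \ref{known}, and for $n=3$ we take it positive and even.

\medskip\noindent\emph{The case $n\ge4$.}
We claim that $\tr B^{q-1}_t-\tr U^q_t$ is constant on the regular values in $[t_1,t_2]$. At a period $c$, consider the exact sequence
$$
J_c^{q-1}\to B_{c_+}^{q-1}\to B_{c_-}^{q-1}\xrightarrow{\ \p\ }J^q_c\to B^q_{c_+}\to B^q_{c_-}.
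$$
Since $U_{c_+}^{q-1}=0$, the kernel of the first map is $Q_c^{q-1}$. The image of $\p$ lies in $Q^q_c$. The image of $Q_c^q$ in $B^q_{c_+}$ is the kernel of the surjection $U^q_{c_+}\to U^q_{c_-}$. So there is an exact sequence of $\kk[\rho]$-modules
$$
0\to(J_c/Q_c)^{q-1}\to B_{c_+}^{q-1}\to B_{c_-}^{q-1}\to Q^q_c\to U^q_{c_+}\to U^q_{c_-}\to0 ,
$$
and the claim follows from (\ref{free}).

By (\ref{middle}), the constant is zero at $t_1$, and it equals $\tr H^{q-1}(LM,M)-\tr H^q(LM,M)$ at $t_2$. This contradicts Proposition \ref{known}(2).

\medskip\noindent\emph{The case $n=3$.}
A parallelization of $M$ identifies $\bE_N$ with $P_N\times\br^{3N}$, where $\rho$ acts linearly on the second factor. This gives $\rho$-equivariant maps of pointed spaces
$$
(X^N_t\setminus\bE_N|_M)^+\longrightarrow\bar\Omega\wedge S^{3N},
$$
compatible as $t$ varies, which induce $\mu$ on the even part of $H^*(LM,M)$. Let $E_t^*$ be the reduced cohomology of the mapping cone, shifted down by $3N$. There are exact sequences of $\bF_2[\rho]$-modules
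$$
B_t^{q-1}\to E^q_t\to\tilde H^q(\bar\Omega)\to B^q_t
$$
and, as in the proof of Theorem \ref{split},
$$
0\to(J_c/Q_c)^{q-1}\to E^q_{c_+}\to E^q_{c_-}\to Q^q_c\to0 .
$$

The Tate cohomology $\hat H(E)=\ker(1+\rho)/\operatorname{im}(1+\rho)$ vanishes on free modules. By (\ref{free}) and the second sequence, the restriction map $E^q_{t_2}\to E^q_{t_1}$ induces an isomorphism on $\hat H$.

On the other hand, (\ref{middle}) and the first sequence give $E^q_{t_1}\cong\tilde H^q(\bar\Omega)=\bF_2$, so that $\hat H(E^q_{t_1})\ne0$. Under this identification the restriction map is the map $E^q_{t_2}\to\tilde H^q(\bar\Omega)$. It is zero, because $\tilde H^q(\bar\Omega)\to B^q_{t_2}$ is injective. This contradiction completes the proof.
\end{proof}

\end{document}
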